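# The exponential decay of products of Maass forms on $\mathrm{SL}(n,\mathbb R)$

Claude

*Autonomous unpublished manuscript*

### Abstract

We determine the optimal exponential rate of decay for integrals of products of three or more Maass forms on $\mathrm{SL}(n,\mathbb R)$, uniformly in all spectral parameters. The rate is a piecewise linear function which vanishes precisely on Horn's cone.

## Introduction

Let $X=G/K$ with $G=\mathrm{SL}(n,\mathbb R)$, $K=\mathrm{SO}(n)$ and $n\ge3$, and let $\Gamma<G$ be a lattice. A *Maass form* is an $L^2$-normalized cuspidal joint eigenfunction of the invariant differential operators on $\Gamma\backslash X$. The imaginary part of its spectral parameter is its *frequency*. This is a vector in $\mathfrak a:=\{\nu\in\mathbb R^n:\sum\nu_a=0\}$, defined up to permutation. We study the integrals
$$\int_{\Gamma\backslash X}\psi_1\cdots\psi_k\qquad(k\ge3)$$
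of products of Maass forms.

If all factors but one are fixed, such integrals decay exponentially. The precise exponent was found by Sarnak for $\mathrm{SL}(2,\mathbb C)$ [Sa94], by Petridis and by Bernstein and Reznikov for $\mathrm{SL}(2,\mathbb R)$ [Pe95], [BeRe99], and by Krötz and Stanton for all groups of rank one [KrSt04]. For $\mathrm{SL}(2,\mathbb R)$ the dependence on all three parameters is governed by a quotient of Gamma functions, because invariant trilinear forms are unique (cf. [BeRe04]). On general compact manifolds, decay outside the triangle inequalities is studied in [Wy22].

In higher rank this uniqueness fails. The known bounds for $\mathrm{SL}(n,\mathbb R)$ come from holomorphic continuation to the crown domain of [AkGi90] (cf. [KrSt04], [KrOp08]). That domain is built on the polytope $\Omega=\{Y\in\mathfrak a:|Y_a-Y_b|<\frac\pi2\}$, and the exponent attached to it is
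$$\sup_{Y\in\Omega}\langle\nu,Y\rangle=\frac\pi4\sum_a|\nu_a|.$$
The problem of finding the precise decay is discussed in [KrOp08, §12.3], where it is noted that the higher rank bounds are not optimal.

To describe the optimal exponent, write $\mathfrak a^+$ for the cone of weakly decreasing vectors. A *chain of type* $\nu\in\mathfrak a$ consists of real matrices $q_j$ of size $(j+1)\times j$ and $p_j$ of size $j\times(j+1)$, $1\le j<n$, such that
$$p_jq_j-q_{j-1}p_{j-1}=(\nu_j-\nu_{j+1})\mathbf 1\qquad(q_0p_0:=0).$$
Its *end* $\xi:=\nu_n\mathbf 1+q_{n-1}p_{n-1}$ has eigenvalues $\nu_1,\dots,\nu_n$. For $\boldsymbol\nu=(\nu^1,\dots,\nu^k)\in(\mathfrak a^+)^k$ set
$$r(\boldsymbol\nu):=\min\ \frac14\sum_{s=1}^k\sum_{j=1}^{n-1}\big|p^s_j-(q^s_j)^T\big|^2 .$$
Here $|\cdot|$ is the Hilbert–Schmidt norm, and the minimum runs over all chains of types $\nu^1,\dots,\nu^k$ with $\xi^1+\dots+\xi^k=0$. We extend $r$ to $\mathfrak a^k$ by permutation invariance in each $\nu^s$.

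**Theorem A.** *For every lattice $\Gamma$ and every $\varepsilon>0$ there is a constant $C$ such that all Maass forms $\psi_1,\dots,\psi_k$ with frequencies $\boldsymbol\nu$ satisfy*
$$\Big|\int_{\Gamma\backslash X}\psi_1\cdots\psi_k\Big|\le C\exp\Big(-\frac\pi2r(\boldsymbol\nu)+\varepsilon|\boldsymbol\nu|\Big).$$

The next result shows that no larger continuous homogeneous function can replace $r$. We write $\varphi_\lambda$ for the spherical functions of $G$.

**Theorem B.** (i) *Uniformly as $|\boldsymbol\nu|\to\infty$ in $\mathfrak a^k$,*
$$\int_G\varphi_{i\nu^1}\cdots\varphi_{i\nu^k}\,dg=\exp\big(-\pi r(\boldsymbol\nu)+o(|\boldsymbol\nu|)\big).$$

(ii) *Suppose that each $\nu^s$ has distinct entries. Then there is an $R>0$ such that every compact manifold $\Gamma\backslash X$ of injectivity radius greater than $R$ carries, as $t\to\infty$, Maass forms with frequencies $t\boldsymbol\nu+o(t)$ and*
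$$\Big|\int_{\Gamma\backslash X}\psi_1\cdots\psi_k\Big|=\exp\Big(-\frac\pi2t\,r(\boldsymbol\nu)+o(t)\Big).$$

**Theorem C.** (i) *The function $r$ is continuous, positively homogeneous and piecewise linear, and it is convex on $(\mathfrak a^+)^k$. It vanishes exactly when there are symmetric matrices with spectra $\nu^1,\dots,\nu^k$ and sum zero.*

(ii) *One has $r(0,0,\nu)\ge\frac12\sum_a|\nu_a|$, with equality if and only if $-\nu$ is a permutation of $\nu$.*

(iii) *Let $n=k=3$ and $\boldsymbol\rho=(\rho,\rho,\rho)$ with $\rho=(1,0,-1)$. Let $\mathcal W$ be the Weyl group of the root system of type $E_6$ formed by the functionals $\nu^s_a-\nu^s_b$ and $\pm(\nu^1_a+\nu^2_b+\nu^3_c)$. Then on $(\mathfrak a^+)^3$*
$$r(\boldsymbol\nu)=\max_{w\in\mathcal W}\langle w\boldsymbol\nu-\boldsymbol\nu,\boldsymbol\rho\rangle .$$
*In particular $r(0,0,\nu)=\max(\nu_1-\nu_2,\nu_2-\nu_3)$.*

So for triple products with two fixed factors, Theorem A improves the crown exponent in every direction which is not self-dual. For $n=3$ and $\nu=(2t,-t,-t)$ the exponent $\pi t$ becomes $\frac32\pi t$. We do not determine the subexponential factors. We also make no claim of a lower bound for one prescribed pair $\psi_1,\psi_2$ on one prescribed lattice.

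Here is the idea of the proof. Godement sections (cf. [Ja09]) express the integral as the value of a semi-invariant distribution on a Gaussian. We compare this value with the other Hermite coefficients of the distribution, using the weights $e^{-\beta N}$, where $N$ is the number operator. An estimate of Agmon type gives the upper bound. A monotonicity argument in the spirit of Almgren's frequency function gives the lower bound.

The description of matrices with sum zero by a star-shaped quiver is taken from [Cr03]. For complex groups, the analogue of our Gaussian integral is known as the sphere partition function of this quiver (cf. [BePa11], [Ga23]).

## 1. Notation

Set $\rho_a=\frac{n+1}2-a$ and $\boldsymbol\rho=(\rho,\dots,\rho)$. For $\lambda\in\mathfrak a_{\mathbb C}$ let $I(\lambda)$ be the space of functions on $G$ with
$$F(bg)=\prod_a|b_{aa}|^{\lambda_a+\rho_a}F(g)\qquad(b\text{ upper triangular}),$$
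normed by $L^2(K)$. Let $v_\lambda\in I(\lambda)$ be equal to $1$ on $K$, so that $\varphi_\lambda(g)=\int_Kv_\lambda(\kappa g)\,d\kappa$. A Maass form has *parameter* $\lambda$ if it has the same eigenvalues as $v_\lambda$. In that case $\varphi_\lambda$ is positive definite, and so $|\operatorname{Re}\lambda|\le|\rho|$. Our reference for spherical analysis is [He84].

### The space of chains

Let $V_1$ be the space of tuples $(q_j)_{j<n}$ of real $(j+1)\times j$ matrices. Put
$$V=V_1^k,\qquad L=\prod_{j<n}\mathrm{GL}(j,\mathbb R),\qquad H=L^k\times\{g\in\mathrm{GL}(n,\mathbb R):\det g=\pm1\}.$$
A pair $(l,g)$ acts on $V_1$ by $q_j\mapsto l_{j+1}q_jl_j^{-1}$, where $l_n:=g$. Thus $H$ acts on $V$ with kernel $\{\pm1\}$. The space $V$ is the representation space of the quiver with $k$ legs of dimensions $1,\dots,n-1$ attached to a central vertex of dimension $n$.

Write $K_H$ for the product of the orthogonal groups in $H$, and $\mathfrak h\subseteq\operatorname{End}(V)$ for the Lie algebra of $H$. Define characters by
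$$l^\lambda=\prod_{j<n}|\det l_j|^{\lambda_{j+1}-\lambda_j},\qquad h^{\boldsymbol\lambda}=\prod_s(l^s)^{\lambda^s}.$$
Let $\zeta_{\boldsymbol\lambda}$ be the differential of $h^{\boldsymbol\lambda}$.

The group $H$ acts on $W=V\times V$ by $h(q,p)=(hq,h^{-T}p)$. Set
$$M(\boldsymbol\nu)=\{(q,p)\in W:(\forall Y\in\mathfrak h)\ \langle Yq,p\rangle=\zeta_{\boldsymbol\nu}(Y)\},$$
$$E(q,p)=\tfrac12(|q|^2+|p|^2),\qquad m(\boldsymbol\nu)=\min_{M(\boldsymbol\nu)}E .$$
After transposing the components of $p$, the set $M(\boldsymbol\nu)$ consists exactly of the chains of types $\nu^s$ whose ends add up to zero. A chain satisfies $\operatorname{tr}p_jq_j=\sum_{a\le j}(\nu_a-\nu_{j+1})$. Hence on $M(\boldsymbol\nu)$
$$E=2\langle\boldsymbol\nu,\boldsymbol\rho\rangle+\tfrac12\sum_{s,j}|p_j^s-(q_j^s)^T|^2,\tag{1.1}$$
and consequently
$$m(\boldsymbol\nu)=2\langle\boldsymbol\nu,\boldsymbol\rho\rangle+2r(\boldsymbol\nu)\qquad(\boldsymbol\nu\in(\mathfrak a^+)^k).\tag{1.2}$$

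We will use the Kempf–Ness theorem [KeNe79] for a complex reductive group. A vector with vanishing moment map has a closed orbit, and two such vectors on which all invariant polynomials agree are conjugate under the maximal compact subgroup.

### Operators

Let $\omega(h)f(q)=|\det_Vh|^{-1/2}f(h^{-1}q)$ on the Schwartz space $\mathcal S(V)$. Let $\gamma$ be the unit vector proportional to $e^{-|q|^2/2}$, let $(f_\alpha)$ be the Hermite basis, and define $Nf_\alpha=|\alpha|f_\alpha$. Write $\mathcal F_d$ for the span of the $f_\alpha$ with $|\alpha|\le d$. The same notation is used on $V_1$.

For a polynomial $F$ on $W$ let $\operatorname{Op}(F)$ be its Weyl quantization, with $p\mapsto i\,\partial/\partial q$. Then
$$\operatorname{Op}(\langle Yq,p\rangle)=-i\,d\omega(Y),\qquad e^{\beta N/2}\operatorname{Op}(F)e^{-\beta N/2}=\operatorname{Op}(F\circ R_\beta),\tag{1.3}$$
where
$$R_\beta(q,p)=(cq+ic'p,\ cp-ic'q),\qquad c=\cosh\tfrac\beta2,\quad c'=\sinh\tfrac\beta2 .$$
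We call $\operatorname{Op}(F)$ *invariant* if $F$ is $H$-invariant. The invariant operators form a $*$-algebra which commutes with $\omega(H)$.

## 2. The minimal energy

Call $(q,p)$ *balanced* if $\langle Yq,q\rangle=\langle Yp,p\rangle$ for all $Y\in\mathfrak h$. As $M(\boldsymbol\nu)$ is $H$-invariant, every minimizer of $E$ on it is balanced. Put $x=\frac12(q+p)$ and $y=\frac12(q-p)$, so that $E(q,p)=|x|^2+|y|^2$. Treating symmetric and skew $Y$ separately, one sees that $(q,p)$ is a balanced point of $M(\boldsymbol\nu)$ if and only if
$$(x,y)\in M(0)\quad\text{and}\quad(\forall Y\in\mathfrak h)\ \ \langle Yx,x\rangle-\langle Yy,y\rangle=\zeta_{\boldsymbol\nu}(Y).\tag{2.1}$$

Let $M_{\mathbb C}$ be the complex variety defined by the equations of $M(0)$.

**Lemma 2.1.** *The variety $M_{\mathbb C}$ is irreducible and $M(0)$ is Zariski dense in it. A generic $w\in M(0)$ has stabilizer $\{\pm1\}$ in $H$, and there is a $C=C(w)$ with $|h|+|h^{-1}|\le C(1+|hw|)^C$ for all $h\in H$.*

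*Proof.* The points of $M_{\mathbb C}$ are the modules over the preprojective algebra of our quiver. At each vertex, twice the dimension is at most the sum of the neighbouring dimensions, since $2n\le k(n-1)$. By [Cr01, Th. 1.2 and Th. 8.1], under this condition the variety is irreducible and its generic point is a simple module, except possibly in three cases:

- the dimension vector is divisible;
- two adjacent vertices have dimension $1$;
- an edge at a vertex of dimension $1$ separates that vertex from a part of the quiver on which the dimension vector is divisible.

None of these occurs here.

Over a nonempty Zariski open subset of $V_{\mathbb C}$, the variety $M_{\mathbb C}$ is a vector bundle defined over $\mathbb R$. This gives the density. A simple module has a closed orbit and only scalar automorphisms. Its orbit map is therefore a finite morphism, which yields the inequality. ∎

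**Proposition 2.2.** (i) *The function $m$ is finite, convex, positively homogeneous and piecewise linear on $\mathfrak a^k$.*

(ii) *For all $\boldsymbol\nu$ and $\varepsilon>0$ there is a $z\in M(\boldsymbol\nu)$ with $E(z)\le m(\boldsymbol\nu)+\varepsilon$ and the following property: if $u_j\to z$ and $h_ju_j\to z$, then $h_j\to\{\pm1\}$.*

*Proof.* Let $H_0$ be the identity component of $H$. Choose finitely many nonzero homogeneous generators $F_j$ of the algebra spanned by the $H_0$-semi-invariants on $M_{\mathbb C}$, with $F_j(hw)=h^{\boldsymbol\nu_j}F_j(w)$. Let $\mathcal C$ be the convex cone spanned by the pairs $(\boldsymbol\nu_j,\deg F_j)$. Fix a generic $w\in M(0)$ at which no $F_j$ vanishes.

By Lemma 2.1, for each $\tau\in\mathbb R$ the minimum
$$\phi(\tau)=\min_{h\in H_0}\big(\tfrac12|e^\tau hw|^2-\log h^{\boldsymbol\nu}\big)$$
is attained. At a minimizer, $w_\tau=e^\tau hw$ solves (2.1). So it gives a balanced point $z_\tau\in M(\boldsymbol\nu)$, and $m$ is finite.

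For an irreducible affine variety with a connected reductive group action, the moment image meets the positive chamber in the convex cone spanned by the highest weights of the coordinate ring [Sj98, §4]. Apply this to $M_{\mathbb C}$, with the scalar multiplications added to the group. The central elements form a face of the chamber. Hence (2.1) for a minimizer gives $(\boldsymbol\nu,m(\boldsymbol\nu))\in\mathcal C$.

Conversely, let $(\boldsymbol\nu,d)=\sum c_j(\boldsymbol\nu_j,\deg F_j)$ with $c_j\ge0$. Then
$$\log h^{\boldsymbol\nu}+d\tau=\sum_jc_j\log\frac{|F_j(e^\tau hw)|}{|F_j(w)|}\le C+\tfrac12|e^\tau hw|^2,$$
so $\phi(\tau)\ge d\tau-C$. On the other hand,
$$\phi(\tau-\delta)\le\phi(\tau)-\tfrac12(1-e^{-2\delta})E(z_\tau).$$
Iterating this with small $\delta>0$ shows that $\inf_\tau E(z_\tau)\le d$. Thus $m(\boldsymbol\nu)=\min\{d:(\boldsymbol\nu,d)\in\mathcal C\}$, which proves (i). Moreover, some $z=z_\tau$ has $E(z)\le m(\boldsymbol\nu)+\varepsilon$.

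For (ii), write $h_j=\kappa_je^{Y_j}$ with $\kappa_j\in K_H$ and $Y_j$ symmetric. Suppose that $|Y_j|\ge\delta>0$ along a subsequence, and let $Y$ be a limit point of $\delta Y_j/|Y_j|$. Convexity of $t\mapsto|e^{tY_j}u_j|^2$ gives $|e^Yz|\le|z|$. Since $z$ is balanced, this forces $Yz=0$. Then $Yw_\tau=0$, contradicting Lemma 2.1. So $Y_j\to0$. Every limit point of $\kappa_j$ then fixes $z$, hence $w_\tau$, and equals $\pm1$. ∎

The proof of the next lemma is a special case of the reflection construction of [Na03].

**Lemma 2.3.** *The function $m$ is invariant under permutations of the entries of each $\nu^s$. For $n=k=3$ it is invariant under $\mathcal W$.*

*Proof.* Consider a vertex $v$ of dimension $j$ whose neighbouring spaces have direct sum $U$ of dimension $2j$. All vertices on the legs qualify, and so does the centre if $n=k=3$.

Given a solution of (2.1), collect the maps into $v$ in $A:U\to\mathbb R^j$ and the maps out of $v$, with suitable signs, in $B:\mathbb R^j\to U$. The equations at $v$ read
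$$AB=0,\qquad AA^T-B^TB=\zeta_v\mathbf 1 .$$
Here $\zeta_v=\nu^s_{j+1}-\nu^s_j$ on a leg, and $\zeta_v=-\sum_s\nu^s_n$ at the centre. The equations at the neighbours involve $A$ and $B$ only through the diagonal blocks of $BA$ and $BB^T-A^TA$.

There are orthonormal bases $(e_l)$ of $\mathbb R^j$ and $(u_l,u_l')$ of $U$ with $A^Te_l=a_lu_l$, $Be_l=b_lu_l'$ and $a_l^2-b_l^2=\zeta_v$. Interchange $a_l$ and $b_l$ for all $l$. This preserves $BA$ and the energy, changes the sign of $\zeta_v$, and adds $\zeta_v$ to the neighbouring parameters.

On a leg this interchanges $\nu^s_j$ and $\nu^s_{j+1}$. At the centre, for $n=k=3$, it is the orthogonal reflection in the hyperplane $\sum_s\nu^s_3=0$. These reflections generate the groups in question. ∎

### Proof of Theorem C

(i) The first sentence follows from (1.2) and Proposition 2.2. If $r(\boldsymbol\nu)=0$, then the ends of minimizing chains are symmetric. Conversely, let $\xi$ be symmetric with spectrum $\nu\in\mathfrak a^+$. Then $\xi-\nu_n=q_{n-1}q_{n-1}^T$ for some $q_{n-1}$, and $\nu_n+q_{n-1}^Tq_{n-1}$ is symmetric with spectrum $\nu_1,\dots,\nu_{n-1}$. By induction $\xi$ is the end of a chain with $p_j=q_j^T$.

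(ii) In a chain of type $0$ we have $|p_j-q_j^T|^2=|p_j|^2+|q_j|^2$. For $j=n-1$ this is at least twice the trace norm $\|\xi\|_1$. So minimizing chains satisfy
$$2r(0,0,\nu)\ge\|\xi^1\|_1+\|\xi^2\|_1\ge\|\xi^3\|_1\ge\sum_a|\nu_a| .$$
Equality forces $p_j=0$ and $q_j=0$ for $j<n-1$ in the first two chains. Then $(\xi^1)^2=(\xi^2)^2=0$, so all odd powers of $\xi^1+\xi^2$ have trace zero. Hence $-\nu$ is a permutation of $\nu$.

Conversely, if the nonzero entries of $\nu$ are $\pm t_l$, take $\xi^1=\bigoplus_l\left(\begin{smallmatrix}0&t_l\\0&0\end{smallmatrix}\right)\oplus0$ and $\xi^2=(\xi^1)^T$. Factoring these by their singular value decompositions gives equality.

(iii) By Horn's theorem for real symmetric $3\times3$ matrices (cf. [Fu00]), the zero set of $r$ in $(\mathfrak a^+)^3$ is given by
$$\nu^1_a+\nu^2_b+\nu^3_c\ge0\ \ (a+b+c=5),\qquad\nu^1_a+\nu^2_b+\nu^3_c\le0\ \ (a+b+c=7).$$
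This cone is bounded by root hyperplanes and has $\boldsymbol\rho$ as an interior point. So it contains a chamber of $\mathcal W$. By (1.1) we have $m\ge2\langle\cdot,\boldsymbol\rho\rangle$ everywhere, with equality on this cone. Lemma 2.3 now gives $m(\boldsymbol\nu)=2\max_w\langle w\boldsymbol\nu,\boldsymbol\rho\rangle$.

The third component of a vector in $\mathcal W\boldsymbol\rho$ is a weight of $A_2$ of squared length at most $6$. Its dominant conjugate $a\omega_1+b\omega_2$ therefore has $a+b\le3$, so its product with $\nu$ is at most $3\max(\nu_1,-\nu_3)$. The reflections in $\nu^1_1+\nu^2_1+\nu^3_3$ and then $\nu^1_3+\nu^2_3+\nu^3_2$ take $\boldsymbol\rho$ to $(0,0,(1,1,-2))$. As $\mathcal W\boldsymbol\rho=-\mathcal W\boldsymbol\rho$, the bound is attained. Subtracting $\nu_1-\nu_3$ gives the last formula. ∎

## 3. From Gaussians to spherical vectors

Let $q^0\in V_1$ consist of the standard inclusions $\mathbb R^j\to\mathbb R^{j+1}$. For $f\in\mathcal S(V_1)$ and $l_n=g\in G$ define
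$$T_\lambda f(g)=\int_L(\omega(l,g)f)(q^0)\,l^{-\lambda}dl=\int_Lf\big((l_{j+1}^{-1}q^0_jl_j)_j\big)\prod_{j<n}|\det l_j|^{1+\lambda_j-\lambda_{j+1}}dl .$$

**Lemma 3.1.** *Let $\operatorname{Re}\lambda$ lie in a fixed compact subset of $\mathfrak a^+$. Then $T_\lambda$ converges absolutely and is a $G$-map $\mathcal S(V_1)\to I(\lambda)$ with $T_\lambda\omega(l)=l^\lambda T_\lambda$. Uniformly in $\lambda$ one has $\sup_K|T_\lambda f|\le C\|(1+N)^Cf\|$. Further,*
$$T_\lambda\gamma=\Lambda(\lambda)v_\lambda,\qquad\Lambda(\lambda)=c_n\prod_{a<b}2^{(\lambda_a-\lambda_b)/2}\,\Gamma\Big(\frac{1+\lambda_a-\lambda_b}2\Big),\quad c_n>0 .$$

*Proof.* To get the transformation law under an upper triangular $b$, multiply each $l_j$ on the left by the upper left $j\times j$ corner of $b$. The other equivariance properties are immediate.

For $f=e^{-|q|^2/2}$ let $F_j(l_j)$ be the integral over $l_1,\dots,l_{j-1}$ of the factors with index less than $j$. The same substitution gives, for $b$ upper triangular and $\kappa\in\mathrm O(j)$,
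$$F_j(b\kappa)=F_j(1)\prod_{a\le j}|b_{aa}|^{j-a+\lambda_a-\lambda_j}.$$
Haar measure on $\mathrm{GL}(j,\mathbb R)$ is $\prod_a|b_{aa}|^{a-j-1}db\,d\kappa$. Therefore
$$F_{j+1}(1)=\mathrm{const}\cdot F_j(1)\prod_{a\le j}\int_0^\infty u^{\lambda_a-\lambda_{j+1}}e^{-u^2/2}du .$$
This proves convergence and the formula for $\gamma$.

The dilations of $V_1$ come from $L$. So $T_\lambda(e^{-\tau|q|^2/2})$ is a power of $\tau$ times $T_\lambda(e^{-|q|^2/2})$, and the exponent has bounded real part. Integrate against $e^{-\tau}\tau^{M-1}d\tau$ with $M$ large. For the weight $w_M=(1+|q|^2/2)^{-M}$ we find that $T_{\operatorname{Re}\lambda}w_M$ is a bounded multiple of $v_{\operatorname{Re}\lambda}$. Since $|f|\le C\|(1+N)^Cf\|\,w_M$, the estimate follows. ∎

Let $\nu^+$ be the decreasing rearrangement of $\operatorname{Im}\lambda$. In the range of Lemma 3.1, Stirling's formula gives
$$\log|\Lambda(\lambda)|=-\tfrac\pi2\langle\nu^+,\rho\rangle+O(\log(2+|\lambda|)).\tag{3.1}$$

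**Definition 3.2.** A positive semidefinite Hermitian form $\sigma$ on $\mathcal S(V)$ is *$A$-admissible with parameter* $\boldsymbol\lambda$ if $|\operatorname{Re}\boldsymbol\lambda|\le A$ and
$$\sigma(f,f)\le A\|(1+N)^Af\|^2,\qquad\sigma(d\omega(Y)f,f')=\zeta_{\boldsymbol\lambda}(Y)\sigma(f,f')\quad(Y\in\mathfrak h).$$
It is *central* if $\sigma(Df,f')=\sigma(f,D^*f')$ for all invariant operators $D$.

**Proposition 3.3.** *For $\boldsymbol\nu\in\mathfrak a^k$ the integral*
$$\sigma_{\boldsymbol\nu}(f,f')=\int_H\langle\omega(h)f,f'\rangle\,h^{-i\boldsymbol\nu}dh$$
*converges absolutely. It defines a central $A$-admissible form with parameter $i\boldsymbol\nu$, with $A$ independent of $\boldsymbol\nu$. Moreover, with a constant $c>0$,*
$$\sigma_{\boldsymbol\nu}(\gamma,\gamma)=c\prod_s|\Lambda(i\nu^s)|^2\int_G\varphi_{i\nu^1}\cdots\varphi_{i\nu^k}\,dg .\tag{3.2}$$

*Proof.* The group $L\times K$ acts transitively, with compact stabilizer, on the open conull set of tuples of injective maps in $V_1$. Hence $\|f\|^2$ is a constant multiple of $\int_K\int_L|(\omega(l,\kappa)f)(q^0)|^2dl\,d\kappa$. By Fubini's theorem,
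$$\int_L\langle\omega(l)f,f'\rangle\,l^{-i\nu}dl=\mathrm{const}\cdot\langle T_{i\nu}f,T_{i\nu}f'\rangle_{L^2(K)} .$$
Apply this on each leg. With the weights $w_M$ and $\nu=0$ we get absolute convergence and the uniform bound, because $\varphi_0^k$ is integrable for $k>2$. With Gaussians we get (3.2). Equivariance and centrality are clear.

For positivity put $I_f=\int_H\omega(h)f\,h^{-i\boldsymbol\nu}dh$ and $J=\int_H\omega(h)\gamma\,dh$. Both converge almost everywhere on $V$, and $(I_f/J)(h^{-1}q)=h^{i\boldsymbol\nu}(I_f/J)(q)$. Inserting $1=J^{-1}\int_H\omega(h)\gamma\,dh$ and changing variables, we obtain
$$\sigma_{\boldsymbol\nu}(f,f)=\int_VI_f\,\bar f=\int_V|I_f|^2\,\frac\gamma J\ge0 .\qquad∎$$

## 4. The upper bound

### Limit measures

Let $\varrho_t$ be positive operators of trace one on $L^2(V)$, where $t\to\infty$ along a sequence. Assume that $\operatorname{tr}\varrho_t(N/t)^j$ is bounded for every $j$. Then there are a subsequence and a probability measure $\mu$ on $W$ such that
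$$\operatorname{tr}(\varrho_tB_t)\to\int_Wb\,d\mu .\tag{4.1}$$
Here $B_t$ is any noncommutative polynomial in the components of $\operatorname{Op}(q)/\sqrt t$ and $\operatorname{Op}(p)/\sqrt t$, and $b$ is the corresponding commutative polynomial.

Indeed, the anti-normally ordered expectations are the moments of the rescaled Husimi measures of $\varrho_t$. These moments are bounded, and reordering changes an expectation by $O(1/t)$. So we may take for $\mu$ a weak limit of the Husimi measures.

For an admissible form $\sigma$ and $\beta>0$ set
$$\Theta(\beta)=\sum_\alpha\sigma(f_\alpha,f_\alpha)e^{-\beta|\alpha|}\ \ge\ \sigma(\gamma,\gamma).$$
Consider $A$-admissible forms $\sigma_t$ with parameters $\boldsymbol\lambda_t=it\boldsymbol\nu+o(t)$ such that
$$(\forall\beta>0)\qquad\liminf t^{-1}\log\Theta_t(\beta)>-\infty .\tag{4.2}$$
The functions $t^{-1}\log\Theta_t$ are convex and decreasing. Along a subsequence they converge to a convex function $a:(0,\infty)\to(-\infty,0]$.

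**Lemma 4.1.** *If $a$ is differentiable at $\beta$, then there is a $z\in W$ with the following properties:*

(i) *$E(z)=-a'(\beta)$, and $\sqrt{\cosh\beta}\,z$ is a balanced point of $M(\boldsymbol\nu)$.*

(ii) *If the $\sigma_t$ are central, then $F(R_\beta z)=F(R_{-\beta}z)$ for all $H$-invariant polynomials $F$.*

*Proof.* Define
$$\langle\varrho_tf,f'\rangle=\Theta_t(\beta)^{-1}\sigma_t(e^{-\beta N/2}f,e^{-\beta N/2}f').$$
The matrix entries of $\varrho_t$ decay exponentially, which justifies the trace computations below.

For $|\delta|<\beta$ we have $\operatorname{tr}\varrho_te^{\delta N}=\Theta_t(\beta-\delta)/\Theta_t(\beta)$. By Chebyshev's inequality, $N/t$ has bounded moments and tends to $-a'(\beta)$ in probability. So a limit measure $\mu$ exists, and $E=-a'(\beta)$ on its support. We show that every $z=(q,p)$ in the support has the remaining properties.

Let $F_Y=\langle Yq,p\rangle$. By (1.3) and admissibility,
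$$\varrho_t\big(\operatorname{Op}(F_Y\circ R_\beta)+i\zeta_{\boldsymbol\lambda_t}(Y)\big)=0 .$$
Multiply by the adjoint of the bracket, divide by $t^2$, and apply (4.1). This gives $F_Y(R_\beta z)=\zeta_{\boldsymbol\nu}(Y)$. For skew $Y$ the equation says that $\langle Yq,p\rangle=0$. For symmetric $Y$ it says
$$\cosh\beta\,\langle Yq,p\rangle+\tfrac i2\sinh\beta\,\big(\langle Yp,p\rangle-\langle Yq,q\rangle\big)=\zeta_{\boldsymbol\nu}(Y).$$
The right side is real, and (i) follows.

For a homogeneous invariant $F$, centrality gives $\varrho_t\operatorname{Op}(F\circ R_\beta)=\operatorname{Op}(F\circ R_{-\beta})\varrho_t$. Hence $\int b\,(F\circ R_\beta-F\circ R_{-\beta})\,d\mu=0$ for every polynomial $b$. Taking for $b$ the complex conjugate of the bracket proves (ii). ∎

**Proposition 4.2.** *Given $A$ and $\varepsilon>0$, there is a $C$ such that every $A$-admissible form with parameter $\boldsymbol\lambda$ satisfies*
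$$\sigma(\gamma,\gamma)\le C\exp\big(-\tfrac\pi2m(\operatorname{Im}\boldsymbol\lambda)+\varepsilon|\boldsymbol\lambda|\big).$$

*Proof.* Suppose not. Since $\sigma(\gamma,\gamma)\le A$ and $m$ is continuous, there is a sequence with $t=|\boldsymbol\lambda_t|\to\infty$, $\boldsymbol\lambda_t/t\to i\boldsymbol\nu$ and
$$\liminf t^{-1}\log\sigma_t(\gamma,\gamma)\ge-\tfrac\pi2m(\boldsymbol\nu)+\varepsilon .$$
Then (4.2) holds and $a\ge-\frac\pi2m(\boldsymbol\nu)+\varepsilon$. But Lemma 4.1(i) gives $-a'(\beta)\ge m(\boldsymbol\nu)/\cosh\beta$ almost everywhere. As $a\le0$ and $\int_0^\infty d\beta/\cosh\beta=\frac\pi2$, this is a contradiction. ∎

### Application to Maass forms

**Lemma 4.3.** *Let $\psi$ be a Maass form with parameter $\lambda$, ordered so that $\operatorname{Re}\lambda\in\mathfrak a^+$. Then there is a $G$-map $\iota:I(\lambda)\to L^2_{\rm cusp}(\Gamma\backslash G)$ of norm at most $1$ with $\iota v_\lambda=\psi$.*

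*Proof.* Since $\varphi_\lambda$ is positive definite, $-\bar\lambda$ is a permutation of $\lambda$. Let $\mathcal A:I(\lambda)\to I(-\bar\lambda)$ be the standard intertwining operator, normalized by $\mathcal Av_\lambda=v_{-\bar\lambda}$. It is a product of rank one operators with parameters $u=\lambda_a-\lambda_b$, $a<b$ (cf. [Kn86, Ch. VII]). Such an operator acts on the $\mathrm{SO}(2)$-type $2l$ by
$$\pm\prod_{j=1}^{|l|}\frac{2j-1-u}{2j-1+u}.$$
As $\operatorname{Re}u\ge0$, we get $\|\mathcal A\|\le1$.

The form $\langle\mathcal AF,F'\rangle_{L^2(K)}$ is $G$-invariant, and $\langle\mathcal A\,gv_\lambda,v_\lambda\rangle=\varphi_\lambda(g)=\langle g\psi,\psi\rangle$. So for $F=\sum c_jg_jv_\lambda$,
$$\Big\|\sum c_jg_j\psi\Big\|^2=\langle\mathcal AF,F\rangle\le\|F\|^2 .$$
Finally, $v_\lambda$ is cyclic in $I(\lambda)$ when $\operatorname{Re}\lambda$ is dominant [Ko69]. ∎

*Proof of Theorem A.* On the smooth vectors of $L^2_{\rm cusp}(\Gamma\backslash G)$, the supremum norm is bounded by a fixed Sobolev norm. For cocompact $\Gamma$ this is Sobolev's lemma. Otherwise $\Gamma$ is arithmetic, and it follows from the boundedness of smoothed cusp forms [HC68], the Dixmier–Malliavin theorem and the closed graph theorem.

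Order the parameters $\lambda^s$ of the $\psi_s$ as in Lemma 4.3 and put
$$P(f_1\otimes\dots\otimes f_k)=\int_{\Gamma\backslash G}\prod_s\iota_sT_{\lambda^s}f_s .$$
The maps $\iota_sT_{\lambda^s}$ commute with $G$. So the Sobolev bound and Lemmas 3.1 and 4.3 bound $P(f_\alpha)$ by a polynomial in $|\alpha|$, independently of the $\psi_s$. Thus $P$ is a tempered distribution, and $P(f)\overline{P(f')}$ is an $A$-admissible form with parameter $\boldsymbol\lambda$, where $A$ depends only on $\Gamma$ and $k$. Moreover,
$$P(\gamma)=\prod_s\Lambda(\lambda^s)\int_{\Gamma\backslash X}\psi_1\cdots\psi_k .$$
Now combine Proposition 4.2, Lemma 2.3, (1.2) and (3.1). ∎

## 5. The lower bound

In this section $\Theta_{\boldsymbol\nu}$ refers to the central form $\sigma_{\boldsymbol\nu}$. Fix a sequence $\boldsymbol\nu_t=t\boldsymbol\nu+o(t)$ and write $\Theta_t=\Theta_{\boldsymbol\nu_t}$. We first find a lower bound which is sharp near $\beta=0$. We then carry it to all $\beta$, and finally to the Gaussian.

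**Lemma 5.1.** $\ \liminf t^{-1}\log\Theta_t(\beta)\ge-(e^\beta-1)\,m(\boldsymbol\nu)$.

*Proof.* Take $z$ as in Proposition 2.2(ii). Its stabilizer is finite, so the moment map is a submersion at $z$. Hence there are $z_t=(q_t,p_t)\in M(\boldsymbol\nu_t/t)$ with $z_t\to z$. Let
$$f_t(u)=e^{-i\sqrt t\langle p_t,u\rangle}\gamma(u-\sqrt t\,q_t).$$
A Gaussian integration gives
$$\langle\omega(h)f_t,f_t\rangle\,h^{-i\boldsymbol\nu_t}=\langle\omega(h)\gamma,\gamma\rangle\,e^{-t\Phi_t(h)},$$
where $\Phi_t$ depends smoothly on $(h,z_t,\boldsymbol\nu_t/t)$ and $\Phi_t(1)=0$. We have $d\Phi_t(1)=0$ because $z_t\in M(\boldsymbol\nu_t/t)$. Computing the overlap of the Wigner functions, one finds
$$2\operatorname{Re}\Phi_t(h)=\min_{u\in W}\big(|u-z_t|^2+|hu-z_t|^2\big).$$

At $h=e^Y$ this equals $\frac12|Yz_t|^2+O(|Y|^3)$, with a positive definite quadratic term. Outside any neighbourhood of $\pm1$ it is bounded below by a positive constant for large $t$, by Proposition 2.2(ii). The amplitude is integrable by Proposition 3.3, and the points $\pm1$ contribute equally. So stationary phase [Hö83, Th. 7.7.5] gives $\sigma_{\boldsymbol\nu_t}(f_t,f_t)\ge c\,t^{-\dim H/2}$ with $c>0$.

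By the Cauchy–Schwarz inequality,
$$\sigma_{\boldsymbol\nu_t}(f_t,f_t)\le\Theta_t(\beta)\,\|e^{\beta N/2}f_t\|^2=\Theta_t(\beta)\exp\big(t(e^\beta-1)E(z_t)\big).$$
Let $t\to\infty$ and then $\varepsilon\to0$. ∎

### The frequency function

By Lemma 5.1, condition (4.2) holds. Let $a$ be any subsequential limit as in Section 4, and put $e(\beta)=-a'(\beta)\cosh\beta$, using the right derivative.

**Lemma 5.2.** *The function $e$ is constant with value $m(\boldsymbol\nu)$. In particular $a\ge-\frac\pi2m(\boldsymbol\nu)$.*

*Proof.* We first show that $e$ takes only countably many values. Let $\theta=2\arctan\tanh\frac\beta2$. Discarding countably many $\beta$, we may assume that $a$ is differentiable at $\beta$ and that $\theta/\pi$ is irrational. Take $z=(q,p)$ from Lemma 4.1.

By part (i) of that lemma, the Hermitian moment map of $H_{\mathbb C}$ vanishes at $R_{\pm\beta}z$. Indeed, its components are multiples of $\langle Yq,q\rangle-\langle Yp,p\rangle$ with $Y$ symmetric, and of $\langle Yq,p\rangle$ with $Y$ skew. By part (ii) and the Kempf–Ness theorem, a unitary $u\in H_{\mathbb C}$ takes $R_\beta z$ to $R_{-\beta}z$. On the second factor it acts by $\bar u$. Hence
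$$u(cq+ic'p)=cq-ic'p,\qquad u(cp+ic'q)=cp-ic'q .$$
Adding and subtracting gives $ux=e^{-i\theta}x$ and $uy=e^{i\theta}y$.

The closed group generated by $(u,e^{-i\theta})$ projects onto the circle. So it contains a circle subgroup whose projection has degree $d\neq0$. The generator of this subgroup gives a Hermitian $Y\in\mathfrak h_{\mathbb C}$ with $Yx=dx$ and $Yy=-dy$, all of whose blocks have integer eigenvalues. By (2.1),
$$d\cdot e(\beta)=\cosh\beta\,\big(\langle Yx,x\rangle-\langle Yy,y\rangle\big)=\zeta_{\boldsymbol\nu}(\operatorname{Re}Y).$$
Thus $e(\beta)$ lies in the rational span of the numbers $\nu^s_a$, as required.

Since $-a'$ is decreasing, $e$ is locally of bounded variation and the singular part of its derivative is nonpositive. The absolutely continuous part vanishes, because $e'=0$ almost everywhere on each of the countably many level sets. So $e$ is decreasing.

Lemma 5.1 gives $-(e^\beta-1)m(\boldsymbol\nu)\le a(\beta)\le0$. Hence $a(0+)=0$ and $e(0+)\le m(\boldsymbol\nu)$. On the other hand, $e\ge m(\boldsymbol\nu)$ by Lemma 4.1(i). ∎

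### Reduction to the Gaussian

Write $\|D\|_R$ for the norm of the restriction of an operator $D$ to $\mathcal F_R$.

**Lemma 5.3.** *There is a $C_0$ such that every $K_H$-invariant $f\in\mathcal F_d$ can be written as $f=D\gamma$, where $D$ is invariant of degree at most $d$ and*
$$\|D\|_R\le C_0^d\binom{R+d}d^{1/2}\|f\|\qquad(R\ge0).$$

*Proof.* Use the creation operators to identify $\bigcup_d\mathcal F_d$ with $\mathbb C[V]$. By the first fundamental theorem for the orthogonal groups, $\mathbb C[V]^{K_H}$ is generated by finitely many traces of closed words in the matrices $q^s_j$ and their transposes. Replacing the transposes by the $p^s_j$, we get $H$-invariant polynomials $F_j$ on $W$, of degrees $d_j>0$.

Let $D_j=\operatorname{Op}(F_j)$, and let $D_j^+$ be the part of $D_j$ which raises the degree by $d_j$. Then $D_j^+$ is multiplication by a nonzero multiple of the $j$-th generator. We claim that there is a $c>0$ with
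$$\sum_jd^{-d_j}\|(D_j^+)^*f\|^2\ge c\|f\|^2\tag{5.1}$$
for all $K_H$-invariant $f$ which are homogeneous of degree $d\ge1$.

For each single $d$ this holds because the generators generate. If it failed as $d\to\infty$, then (4.1) with $t=d$ would give a point $(q,p)$ of energy $1$ such that $\langle Yq,p\rangle=0$ for skew $Y$ and all generators vanish at $q+ip$. The Kempf–Ness theorem for the complexification of $K_H$ then forces $q+ip=0$. This contradiction proves (5.1).

We now use induction on $d$, the case $d=0$ being trivial. By (5.1) and duality, the top component of $f$ equals $\sum_jD_j^+f_j$, where the $f_j\in\mathcal F_{d-d_j}$ are $K_H$-invariant and $\|f_j\|\le Cd^{-d_j/2}\|f\|$. Since $\|D_j\|_R\le C(1+R)^{d_j/2}$, the remainder $f'=f-\sum_jD_jf_j\in\mathcal F_{d-1}$ satisfies $\|f'\|\le C\|f\|$.

Write $f_j=D^{(j)}\gamma$ and $f'=D'\gamma$ by induction, and put $D=\sum_jD_jD^{(j)}+D'$. Using
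$$\Big(\frac{R+d}d\Big)^{d_j}\binom{R+d-d_j}{d-d_j}\le\binom{R+d}d,$$
we obtain $\|D\|_R\le C'C_0^{d-1}\binom{R+d}d^{1/2}\|f\|$, with $C'$ independent of $d$, $R$ and $C_0\ge1$. It remains to choose $C_0\ge C'$. ∎

**Lemma 5.4.** *For every power $M$ of $2$ there are $\beta$ and $C$ such that $\Theta_{\boldsymbol\nu}(\beta)\le C\,\sigma_{\boldsymbol\nu}(\gamma,\gamma)^{1-1/M}$ for all $\boldsymbol\nu$.*

*Proof.* Write $\sigma=\sigma_{\boldsymbol\nu}$. Let $f=D\gamma$ be as in Lemma 5.3, with $\|f\|\le1$, and put $B=D^*D$. By centrality and the Cauchy–Schwarz inequality, $\sigma(B^j\gamma,\gamma)^2\le\sigma(B^{2j}\gamma,\gamma)\,\sigma(\gamma,\gamma)$. Iteration gives
$$\sigma(f,f)=\sigma(B\gamma,\gamma)\le\sigma(B^M\gamma,\gamma)^{1/M}\sigma(\gamma,\gamma)^{1-1/M}.$$
Since $\|D^*\|_R\le\|D\|_{R+d}$, admissibility yields
$$\sigma(B^M\gamma,\gamma)\le A(1+2Md)^A\,\|D\|_{2Md}^{2M}.$$
Hence $\sigma(f,f)\le C_M^{d+1}\sigma(\gamma,\gamma)^{1-1/M}$. Averaging over $K_H$ does not change $\sigma(f,f)$, so this holds for all unit vectors in $\mathcal F_d$. Sum over the Hermite basis with $\beta>\log C_M$. ∎

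*Proof of Theorem B(i).* Lemmas 5.2 and 5.4, with $M\to\infty$, give
$$\liminf t^{-1}\log\sigma_{\boldsymbol\nu_t}(\gamma,\gamma)\ge-\tfrac\pi2m(\boldsymbol\nu).$$
Proposition 4.2 gives the matching upper bound. This holds for every sequence $\boldsymbol\nu_t=t\boldsymbol\nu+o(t)$. By compactness of the unit sphere and continuity of $m$,
$$\sigma_{\boldsymbol\nu}(\gamma,\gamma)=\exp\big(-\tfrac\pi2m(\boldsymbol\nu)+o(|\boldsymbol\nu|)\big)$$
uniformly. Now use (3.2), (3.1) and (1.2). ∎

## 6. Optimality on compact quotients

It remains to prove Theorem B(ii). We may assume that each $\nu^s$ lies in the interior of $\mathfrak a^+$ and that $t$ is an integer.

**Lemma 6.1.** *There are real-valued, permutation invariant Paley–Wiener functions $U_s$ on $\mathfrak a$ such that $U(\boldsymbol\mu)=\prod_sU_s(\mu^s)$ satisfies $U(\boldsymbol\nu)=1$, and $U^2e^{-\pi r}$ attains its maximum over $(\mathfrak a^+)^k$ only at $\boldsymbol\nu$.*

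*Proof.* Let $(\eta^s)$ be a subgradient at $\boldsymbol\nu$ of the convex function $r|_{(\mathfrak a^+)^k}$. Let $0\le\chi_s\le1$ be a smooth function, equal to $1$ near $\nu^s$ and compactly supported in the open chamber. The invariant extensions of
$$\chi_s(\mu)\exp\big(\tfrac\pi2\langle\eta^s,\mu-\nu^s\rangle-|\mu-\nu^s|^2\big)$$
have the maximum property. Approximate them in the uniform $C^2$-norm by real invariant Paley–Wiener functions with the same value and gradient at $\nu^s$. Near $\boldsymbol\nu$ the property persists because $\log U$ remains strictly concave. Elsewhere it persists because $e^{-\pi r}\le1$. ∎

*Proof of Theorem B(ii).* Choose $R$ so that all $U_s$ have exponential type at most $R/2$. Then $h_s(\lambda)=U_s(-i\lambda/t)^{2t}$ has type at most $R$ for every $t$. By the spherical Paley–Wiener theorem, $h_s$ is the transform of a smooth $K$-invariant function $\kappa_s$ on $X$ supported in the ball of radius $R$.

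Multiply the $k$ corresponding kernels on $\Gamma\backslash X$ and integrate over both variables. If the injectivity radius exceeds $R$, we get
$$\sum_{\psi_1,\dots,\psi_k}\ \prod_sh_s(\lambda^s)\,\Big|\int_{\Gamma\backslash X}\psi_1\cdots\psi_k\Big|^2=\operatorname{vol}(\Gamma\backslash X)\int_X\kappa_1\cdots\kappa_k ,\tag{6.1}$$
where each $\psi_s$ runs through an orthonormal basis of Maass forms.

By spherical inversion, the right side is an integral of the nonnegative quantities $\int_G\prod_s\varphi_{i\mu^s}$ against a nonnegative density. On the unit ball about $t\boldsymbol\nu$ this density is bounded below. So Theorem B(i) shows that the right side is at least $\exp(-\pi t\,r(\boldsymbol\nu)-o(t))$.

On the left, the number of terms with $|\boldsymbol\lambda|\le T$ and the size of their integrals are both polynomially bounded in $T$. Also $|U(-i\boldsymbol\lambda/t)|\le C(1+|\boldsymbol\lambda|/t)^{-1}$. Hence the terms with $|\boldsymbol\lambda|\ge Bt$ are negligible if $B$ is large.

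For $|\boldsymbol\lambda|\le Bt$ put $\boldsymbol\mu=\operatorname{Im}\boldsymbol\lambda/t$, ordered so that $\boldsymbol\mu\in(\mathfrak a^+)^k$. By Theorem A the corresponding term has modulus at most
$$\Big(\big(|U(\boldsymbol\mu)|+O(1/t)\big)^2e^{-\pi r(\boldsymbol\mu)}\Big)^te^{o(t)} .$$
By Lemma 6.1, for each $\delta>0$ the terms with $|\boldsymbol\mu-\boldsymbol\nu|\ge\delta$ are negligible too. Polynomially many terms remain in (6.1), and one of them must satisfy
$$\Big|\int_{\Gamma\backslash X}\psi_1\cdots\psi_k\Big|^2\ge\exp\big(-\pi t\,r(\boldsymbol\nu)-O(\delta)t-o(t)\big).$$
Let $\delta$ tend to $0$ slowly with $t$. Theorem A provides the reverse inequality. ∎

**Remark 6.2.** By residual finiteness, every cocompact lattice in $G$ has a subgroup of finite index to which Theorem B(ii) applies.

## References

[AkGi90] Akhiezer, D. N., and S. G. Gindikin, *On Stein extensions of real symmetric spaces*, Math. Ann. **286**, 1–12, 1990.

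[BePa11] Benvenuti, S., and S. Pasquetti, *3D-partition functions on the sphere: exact evaluation and mirror symmetry*, arXiv:1105.2551.

[BeRe99] Bernstein, J., and A. Reznikov, *Analytic continuation of representations and estimates of automorphic forms*, Ann. of Math. **150**, 329–352, 1999.

[BeRe04] Bernstein, J., and A. Reznikov, *Estimates of automorphic functions*, Mosc. Math. J. **4**, 19–37, 2004.

[Cr01] Crawley-Boevey, W., *Geometry of the moment map for representations of quivers*, Compositio Math. **126**, 257–293, 2001.

[Cr03] Crawley-Boevey, W., *On matrices in prescribed conjugacy classes with no common invariant subspace and sum zero*, Duke Math. J. **118**, 339–352, 2003.

[Fu00] Fulton, W., *Eigenvalues, invariant factors, highest weights, and Schubert calculus*, Bull. Amer. Math. Soc. **37**, 209–249, 2000.

[Ga23] Gaiotto, D., *Sphere quantization of Higgs and Coulomb branches and analytic symplectic duality*, preprint, 2023.

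[HC68] Harish-Chandra, "Automorphic Forms on Semisimple Lie Groups", Lecture Notes in Math. **62**, Springer, 1968.

[He84] Helgason, S., "Groups and Geometric Analysis", Academic Press, 1984.

[Hö83] Hörmander, L., "The Analysis of Linear Partial Differential Operators I", Springer, 1983.

[Ja09] Jacquet, H., *Archimedean Rankin–Selberg integrals*, Contemp. Math. **489**, 57–172, 2009.

[KeNe79] Kempf, G., and L. Ness, *The length of vectors in representation spaces*, Lecture Notes in Math. **732**, 233–243, Springer, 1979.

[Kn86] Knapp, A. W., "Representation Theory of Semisimple Groups", Princeton University Press, 1986.

[Ko69] Kostant, B., *On the existence and irreducibility of certain series of representations*, Bull. Amer. Math. Soc. **75**, 627–642, 1969.

[KrOp08] Krötz, B., and E. Opdam, *Analysis on the crown domain*, Geom. Funct. Anal. **18**, 1326–1421, 2008; arXiv:math/0606213.

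[KrSt04] Krötz, B., and R. J. Stanton, *Holomorphic extensions of representations: (I) automorphic functions*, Ann. of Math. **159**, 641–724, 2004.

[Na03] Nakajima, H., *Reflection functors for quiver varieties and Weyl group actions*, Math. Ann. **327**, 671–721, 2003.

[Pe95] Petridis, Y., *On squares of eigenfunctions for the hyperbolic plane and a new bound on certain L-series*, Internat. Math. Res. Notices, 111–127, 1995.

[Sa94] Sarnak, P., *Integrals of products of eigenfunctions*, Internat. Math. Res. Notices, 251–260, 1994.

[Sj98] Sjamaar, R., *Convexity properties of the moment mapping re-examined*, Adv. Math. **138**, 46–91, 1998.

[Wy22] Wyman, E. L., *Triangles and triple products of Laplace eigenfunctions*, J. Funct. Anal. **282**, 2022; arXiv:2103.03336.
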